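\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[authoryear,round]{natbib}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\W}{\mathsf{W}}
\newcommand{\e}{\mathsf{e}}
\newcommand{\SEP}{\mathsf{SEP}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newenvironment{assumption}[1]{\medskip\noindent\textbf{(#1)}\itshape}{\par\medskip}

\begin{document}

\begin{center}
{\Large\textbf{\textsf{Lipschitz extension from $L_p$ beyond random partitions}}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
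\end{center}

\begin{abstract}
\noindent
Random partitions give the best known bounds for extending Lipschitz maps from subsets of $L_p$ into arbitrary Banach spaces. On $\ell_p^n$ with $p\ge 2$ they lose a factor of order $\sqrt n$, and this loss is known to be necessary when $p=\infty$. We prove that it is not necessary for any finite $p$. More generally, if $2\le p<\infty$ and $\cC\subset L_p$ has doubling dimension at most $n$, then every Lipschitz map from $\cC$ to a Banach space extends to $L_p$ with loss $O(\sqrt n/(\log n)^{\alpha})$, where $\alpha>0$ depends only on $p$. The proof replaces the average over partitions by an average against the transition kernel of a reversible Markov chain, stopped at a scale where its Gaussian width has stabilized.

\medskip
\noindent\emph{Index Terms} --- Lipschitz extension, random partitions, kernels, doubling sets, reversible Markov chains, Gaussian width.

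\medskip
\noindent\emph{2020 Mathematics Subject Classification}: 46B85, 54C20, 60J27.
\end{abstract}

\section{Introduction}

Let $\cC$ be a subset of a metric space $\mathcal M$, and let $f$ be a $1$-Lipschitz map from $\cC$ to a Banach space. In general, extending $f$ to $\mathcal M$ increases its Lipschitz constant. The smallest constant that suffices for all subsets, targets and maps is the Lipschitz extension modulus $\e(\mathcal M)$. \citet{JLS86} proved that it is $O(n)$ for every $n$-dimensional normed space.

The later improvements for the spaces $\ell_p^n$ come from one construction, due to \citet{LN05}. One partitions the space at random, sends each cell to a nearby point of $\cC$, and averages the resulting values of $f$. The loss is at most a constant times the separation modulus $\SEP(\mathcal M)$. This is the least $\sigma$ such that, for each $\Delta$, some random partition into cells of diameter at most $\Delta$ separates any $x,y$ with probability at most $\sigma d(x,y)/\Delta$. One has $\SEP(\ell_p^n)\asymp n^{\max(1/2,1/p)}$, by \citet{CCGGP98} for $p\le2$ and by \citet{Na24} for $p>2$. In particular
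\begin{equation}\label{eq:known}
\e(\ell_p^n)=O(\sqrt n),\qquad 2\le p\le\infty .
\end{equation}
Recently, \citet{NR25} obtained the bound $O(p^2\sqrt{\log m})$ for $m$-point subsets of $L_p$, $p>2$, together with analogous statements for doubling subsets.

\citet{Na24} showed that \eqref{eq:known} is sharp for $p=\infty$. For finite $p$, the known lower bounds are smaller by a power of $n$. For instance, $n^{1/2-1/p}$ comes from the linear theory, and $n^{1/4}$ holds for $p=2$ \citep{MN13}; see \citet{Na24} for a full account. It has remained open whether \eqref{eq:known} is sharp for some finite $p$. Better partitions cannot help, since the order of the separation modulus is known.

We prove that \eqref{eq:known} is sharp for no finite $p$. The result covers all $n$-dimensional subspaces of $L_p$, and even all subsets of $L_p$ of doubling dimension $n$. The gain is a power of $\log n$, and we do not determine the order of growth of $\e(\ell_p^n)$. For $p>2$ the problem cannot be reduced to the Euclidean one by a linear change of norm, which would cost $n^{1/2-1/p}$. We use instead a Euclidean structure that depends on the point and on the scale.

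Several ideas are borrowed. Reversible chains entered extension theory with \citet{Ba92}, and we use the forward--backward martingale decomposition as \citet{NPSS06} do. Bounding gradients of a heat kernel by entropy increments follows \citet{BDKY15}. The search for a scale at which a monotone quantity stabilizes is in the spirit of \citet{Ho14}. Our main inequality, Lemma~\ref{lem:key}, is a relative of the growth condition for Gaussian processes \citep{Ta14}. We prove it with the Gaussian observation process that underlies stochastic localization \citep{El13}. Links between Gaussian correlation and rate--distortion theory also appear in \citet{Li25}.

Section 2 fixes the notation and reduces extension to the construction of a kernel. Section 3 reduces that construction to an inequality for reversible chains. The main results are in Section 4, and all proofs are gathered in Section 5.

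\section{Notations and first definitions}

\subsection{Notations}

We write $\|\cdot\|$ for the norm of $L_p$ or $\ell_p^N$, and $|\cdot|_2$ for the Euclidean norm of $\R^N$. Products, powers and absolute values of vectors are taken coordinatewise. For a random vector $U$ in $\R^N$, put $\|U\|_{[r]}=(\E\sum_i|U_i|^r)^{1/r}$. Entropy $H$ and mutual information $I$ use natural logarithms. The letter $C$ denotes constants that depend only on $p$.

A set is $s$-separated if its distinct points are at distance at least $s$. Dimension is measured as follows, for a real number $n\ge2$.

\begin{assumption}{H1}
For all $R\ge s>0$, every $s$-separated subset of diameter at most $R$ has at most $(4R/s)^n$ points.
\end{assumption}

Comparing volumes shows that subsets of an $n$-dimensional normed space satisfy \textbf{(H1)}. So does a $\Lambda$-doubling set, with $n=\max(2,\log_2\Lambda)$. The condition passes to subsets and is invariant under dilations.

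\subsection{Regular kernels}

Let $S\subset L_p$ be $1$-separated. A \emph{kernel} for $S$ is a family of probability measures $K_x$ on $S$, indexed by the points $x$ with $d(x,S)\le3$. It is \emph{$L$-regular} if, for all such $x,y$,
\[
\W(K_x,K_y)\le L\|x-y\|\qquad\text{and}\qquad\int\|z-x\|\,K_x(dz)\le L,
\]
where $\W$ is the Wasserstein distance of order one. A kernel defines the local average $x\mapsto\int f\,dK_x$. The standard Whitney gluing turns such averages into an extension.

\begin{proposition}\label{prop:glue}
Let $L\ge1$. Assume that every $1$-separated subset of $L_p$ satisfying \textbf{\upshape(H1)} has an $L$-regular kernel. If $\cC\subset L_p$ satisfies \textbf{\upshape(H1)}, then every $1$-Lipschitz map from $\cC$ to a Banach space has a $CL$-Lipschitz extension to $L_p$.
\end{proposition}

A random partition gives a kernel, namely the law of the representative of the cell of $x$. Its regularity is estimated by charging the diameter of a cell each time two points are separated. General kernels allow cancellations that this estimate ignores.

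\section{Relation between kernels and reversible chains}

By duality, it is enough to build kernels that are regular on average. The averages can be encoded by a chain of the following kind.

\begin{assumption}{H2}
The sets $S,V\subset\ell_p^N$ are finite. The set $S$ is $1$-separated and satisfies \textbf{\upshape(H1)}, and $d(x,S)\le4$ for all $x\in V$. The process $(X_t)_{t\in\R}$ is a stationary reversible Markov chain on $V$, with stationary law $\pi>0$ and jump rates $r(x,y)$. Its jumps have length at most $\varepsilon$, and
\[
\sum_yr(x,y)\|x-y\|^2\le1\qquad\text{for all }x\in V.
\]
\end{assumption}

We say that $\varepsilon$ is \emph{small} if it lies below a positive threshold depending only on $p$, $n$, $N$ and the diameter of $V\cup S$. Let $P_t$ be the semigroup of the chain and let $q(x)$ be a nearest point to $x$ in $S$. Denote by $K^t_x$ the law of $q(X_t)$ given $X_0=x$.

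\begin{proposition}\label{prop:dual}
Let $L\ge1$. Assume that, for every chain satisfying \textbf{\upshape(H2)} with $\varepsilon$ small, there is $t>0$ such that
\begin{equation}\label{eq:goal}
\sum_{x,y}\pi(x)r(x,y)\|x-y\|\,\W(K^t_x,K^t_y)\le L
\quad\text{and}\quad
\E\|q(X_t)-X_0\|\le L.
\end{equation}
Then every $1$-separated subset of $L_p$ satisfying \textbf{\upshape(H1)} has a $13L$-regular kernel.
\end{proposition}

\section{Two bounds below the partition barrier}

Our first bound concerns transition kernels.

\begin{theorem}\label{th:chain}
Let $2<p<\infty$. There are $\alpha>0$, $C$ and $n_0$, depending only on $p$, with the following property. If $n\ge n_0$ and \textbf{\upshape(H2)} holds with $\varepsilon$ small, then \eqref{eq:goal} holds for some $t>0$ with $L=C\sqrt n/(\log n)^{\alpha}$.
\end{theorem}

The proof gives $\alpha=\min\{1,(p-2)/4\}/(128p^3)$, a value we have not tried to optimize. The second bound is the extension theorem.

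\begin{theorem}\label{th:main}
Let $2\le p<\infty$. There are $\alpha>0$ and $C$, depending only on $p$, with the following property. If $\cC\subset L_p$ satisfies \textbf{\upshape(H1)}, then every $1$-Lipschitz map from $\cC$ to any Banach space has an extension to $L_p$ with Lipschitz constant at most
\[
C\,\frac{\sqrt n}{(\log n)^{\alpha}}.
\]
\end{theorem}

For $\Lambda$-doubling subsets of $L_p$, the loss is thus $O(\sqrt{\log\Lambda}/(\log\log\Lambda)^\alpha)$ as $\Lambda\to\infty$. For normed spaces we obtain the following.

\begin{corollary}\label{cor}
If $2\le p<\infty$ and $n\ge2$, every $n$-dimensional subspace $E$ of $L_p$ satisfies $\e(E)\le C\sqrt n/(\log n)^\alpha$. Moreover, for fixed $p\in[1,\infty]$, the ratio $\e(\ell_p^n)/\SEP(\ell_p^n)$ tends to zero if $p<\infty$, and stays bounded below if $p=\infty$.
\end{corollary}

The proof of Theorem~\ref{th:chain} runs as follows. Along the chain, $K^t_x$ varies in total variation at rate about $\sqrt{n/t}$, and it lives at distance about $\sqrt t$ from $x$. The product of these two quantities is the familiar $\sqrt n$.

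To do better, we first find a long range of scales on which the coordinatewise variances of the chain barely change. They define a weighted Euclidean norm. In that norm, the Gaussian width of the displacement, divided by $\sqrt t$, is bounded and almost increasing, so it is almost constant at most scales. At such a scale, the endpoint of the chain can be located accurately by an observation that says very little about its first steps. Finally, a smoothed test function hardly feels the remaining error, because its linear part costs no factor $\sqrt n$ and its quadratic part is small.

\section{Proofs}

\begin{proof}[Proof of Proposition \ref{prop:glue}]
Put $d(x)=d(x,\cC)$. For $k\in\mathbb Z$, let $S_k$ be a maximal $2^k$-separated subset of $\cC$. Average $f$ against a dilated regular kernel for $S_k$. This gives an $L$-Lipschitz map $F_k$ on $\{d\le2^{k+1}\}$ such that
\[
\|F_k(x)-f(z)\|\le L2^k+\|x-z\|\qquad\text{for all }z\in\cC .
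\]
Set $\chi_k(x)=(1-|\log_2d(x)-k|)_+$ and $F=\sum_k\chi_kF_k$ on $\{d>0\}$. On the closure of $\cC$, let $F$ be the continuous extension of $f$. Then $\|F(x)-f(z)\|\le CL\|x-z\|$ for all $x$ and all $z\in\cC$.

Fix $x$ with $d(x)>0$, and $z\in\cC$ with $\|x-z\|\le2d(x)$. Near $x$, the sum $F-f(z)=\sum_k\chi_k(F_k-f(z))$ has at most three nonzero terms. In each of them, $\chi_k$ is $C/d(x)$-Lipschitz and $\|F_k-f(z)\|\le CLd(x)$. So $F$ is locally $CL$-Lipschitz on $\{d>0\}$. A segment either stays in $\{d>0\}$ or meets the closure of $\cC$. In both cases, the Lipschitz bound between its endpoints follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dual}]
Bounded subsets of $S$ are finite. Hence the probability measures on $S$ with first moment about $x$ at most $13L$ form a compact set, on which $\W$ is lower semicontinuous. By Tychonoff's theorem, it suffices to define the kernel on a finite set $V_0\subset\{d(\cdot,S)\le3\}$. Replace $S$ by a finite subset containing a nearest point to each element of $V_0$. A finite subset of $L_p$ embeds isometrically in some $\ell_p^N$ \citep{Ba90}, so we may assume that $V_0\cup S\subset\ell_p^N$.

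Take $\varepsilon$ small. Enlarge $V_0$ to a finite set $V$ by subdividing, with mesh at most $\varepsilon$, each segment of length at most $1$ between points of $V_0$. This does not change the diameter of $V_0\cup S$. Consider the convex function of $(K_x)_{x\in V}$ given by
\begin{equation}\label{eq:minimax}
\max_{0<\|x-y\|\le\varepsilon}\frac{\W(K_x,K_y)}{\|x-y\|}+\max_x\int\|z-x\|\,K_x(dz).
\end{equation}
If the first maximum is over an empty set, $K_x=\delta_{q(x)}$ gives the value at most $4$. Otherwise, by the minimax theorem, we may replace the two maxima by averages against a symmetric probability $\sigma$ on pairs and a probability $\sigma_0$ on $V$. Let $\pi$ be the mean of $\sigma_0$, the marginal of $\sigma$, and the uniform law on $V$. Put
\[
r(x,y)=\frac{\sigma(x,y)}{3\pi(x)\|x-y\|^2}.
\]
This chain satisfies \textbf{(H2)}, and by \eqref{eq:goal} each of the two averages is at most $3L$ for the kernel $K^t$. So some kernel makes \eqref{eq:minimax} at most $6L$.

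For $x,y\in V_0$ with $\|x-y\|\le1$, summing along the segment gives $\W(K_x,K_y)\le6L\|x-y\|$. For the other pairs, $\W(K_x,K_y)\le12L+\|x-y\|\le13L\|x-y\|$.
\end{proof}

The proof of Theorem~\ref{th:chain} needs five lemmas. Until it is complete, we assume that $2<p<\infty$, that $n$ is large, and that \textbf{(H2)} holds with $\varepsilon$ small. We set
\[
\gamma=\frac{p-2}4,\quad\gamma'=\min(\gamma,1),\quad
\lambda=(\log n)^{-\gamma'/(4p)},\quad\ell=\lceil\lambda^{-2}\rceil,\quad n'=n\log\frac1\lambda .
\]
The first lemma keeps the ambient dimension $N$ out of all estimates.

\begin{lemma}\label{lem:ent}
Let $\cG$ be a $\sigma$-field.
\begin{itemize}
\item[(i)] Let $\xi$ take values in an $s$-separated subset of $S$. Let $z$ be $\cG$-measurable, with $\E\|\xi-z\|\le R$. Let $\P(A)\le a\le1$, and let $\xi^A$ equal $\xi$ on the event $A$ and a dummy symbol elsewhere. Then
\[
H(\xi^A\mid\cG)\le\log2+6na\log\Big(2+\frac R{sa}\Big).
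\]
\item[(ii)] Let $g$ be a standard Gaussian vector in $\R^N$, independent of $\cG$. Let $\xi$ be discrete and let $U$ be measurable with respect to $(\cG,\xi)$. Then
\[
|\E\langle U,g\rangle|\le\|U\|_{[2]}\sqrt{2H(\xi\mid\cG)} .
\]
\end{itemize}
\end{lemma}

\begin{proof}
For $j\ge1$, \textbf{(H1)} shows that at most $2^{5jn}$ possible values $y$ of $\xi$ satisfy $2+\|y-z\|/s<2^{j+1}$. Hence the weights $(2+\|y-z\|/s)^{-6n}$ have sum at most $1$. Gibbs' inequality gives
\[
H(\xi^A\mid\cG)\le\log2+6n\,\E\big[\one_A\log(2+\|\xi-z\|/s)\big],
\]
and (i) follows from Jensen's inequality on $A$. A law with mean $m$ has relative entropy at least $|m|_2^2/2$ with respect to the standard Gaussian law. Therefore $\|\E[g\mid\cG,\xi]\|_{[2]}^2\le2I(g;\xi\mid\cG)\le2H(\xi\mid\cG)$, which gives (ii).
\end{proof}

Define the vector of coordinatewise quadratic variations
\[
A[s,t]=\int_s^t\sum_yr(X_\tau,y)\,(y-X_\tau)^2\,d\tau .
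\]
By \textbf{(H2)} and Minkowski's inequality, its $\ell_{p/2}$ norm is at most $t-s$.

\begin{lemma}\label{lem:mom}
Let $t\ge1$, $D\ge1$ and $N\varepsilon^p\le D^{-2}$. Then
\[
\|X_t-X_0\|_{[p]}\le C\sqrt t,\qquad
\Big\|\Big(|X_t-X_0|-D\sqrt{A[0,t]}\Big)_+\Big\|_{[p]}\le CD^{-2/p}\sqrt t .
\]
\end{lemma}

\begin{proof}
Let $M$ be the martingale part of $X-X_0$, and let $M'$ be that of the chain reversed on $[0,t]$. Their drifts at time $t$ coincide, so $X_t-X_0=(M_t-M'_t)/2$. The pairs $(M_t,A[0,t])$ and $(M'_t,A[0,t])$ have the same law. It is thus enough to treat $M$.

Fix a coordinate $i$. The martingale $M_i$ has jumps at most $\varepsilon$ and continuous predictable bracket $A_i[0,\cdot]$. Write $A_i=A_i[0,t]$ and $M_i^*=\sup_{s\le t}|M_{i,s}|$. The Burkholder--Rosenthal inequality \citep{Bu73} gives $\E(M_i^*)^p\le C(\E A_i^{p/2}+\varepsilon^p)$. Summing over $i$ proves the first claim.

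Let $v\ge4\varepsilon$. When $|M_i|$ first exceeds $v/2$, it is at most $3v/4$. Apply Chebyshev's inequality to the later increment, stopped when its bracket reaches $4v^2/D^2$. This gives
\[
\P\big(|M_{i,t}|>v,\ A_i<4v^2/D^2\big)\le64D^{-2}\,\P(M_i^*>v/2).
\]
Multiply by $(2v)^p$ and sum over $v=2^j\varepsilon$, $j\ge2$. We get
\[
\E\big[|M_{i,t}|^p\one\{|M_{i,t}|>D\sqrt{A_i}\}\big]\le CD^{-2}\,\E(M_i^*)^p+C\varepsilon^p .
\]
Summing over $i$ proves the second claim.
\end{proof}

Put $\cH(t)=H(q(X_t)\mid X_0)$. Conditioning on an intermediate position shows that $\cH$ is nondecreasing. Lemmas~\ref{lem:ent} and~\ref{lem:mom} give $\cH(\sqrt n)\le Cn\log n$. We now select the range of scales and the Euclidean structure.

\begin{lemma}\label{lem:scale}
There are a power of two $T\le n^{1/2}$, with $T_0:=2^{-3\ell}T\ge n^{1/4}$, and a map $b:V\to[0,\infty)^N$, with $\|b(x)\|_{\ell_{p/2}}\le1$ for all $x$, such that the following hold for $\theta_s=b(X_s)^\gamma$.
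\begin{itemize}
\item[(i)] $\cH(T)-\cH(T_0)\le Cn\ell$.
\item[(ii)] $\|A[0,t]/t-b(X_0)\|_{[p/2]}\le C\lambda^2$ for each power of two $t\in[T_0,T]$.
\item[(iii)] $|\theta_sy|_2\le\|y\|$ for all $y\in\R^N$. If $|s-s'|\le2^{3-\ell}T$, then every random vector $U$ satisfies $\|(\theta_s-\theta_{s'})U\|_{[2]}\le C\lambda^2\|U\|_{[p]}$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $\bar A_t=A[0,t]/t$ and $\varsigma(t)=\|A[0,t]-A[-t,0]\|_{[p/2]}/t$. The space $L_{p/2}$ is uniformly convex of power type $\max(2,p/2)\le p$ \citep[see][]{BCL94}. With stationarity, this gives
\[
\|\bar A_{2t}\|_{[p/2]}^p+C^{-1}\varsigma(t)^p\le\|\bar A_t\|_{[p/2]}^p\le1 .
\]
Hence $\sum_j\varsigma(2^j)^p\le C$.

The powers of two in $[n^{1/4},n^{1/2}]$ contain at least $(\log n)/(C\ell)$ disjoint blocks of $3\ell+1$ consecutive terms. On one of these blocks, (i) holds and $\sum\varsigma(t)^p\le C\ell/\log n$. Call its endpoints $T_0$ and $T$. By H\"older's inequality, the sum of $\varsigma(t)$ over the block is at most
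\[
C\ell(\log n)^{-1/p}\le C\lambda^{2/\gamma'} .
\]

Set $b(x)=\E[\bar A_T\mid X_0=x]$ and $A^-_s=A[s-T,s]/T$. The conditional expectation of $\bar A_T$ given the past is $b(X_0)$. By Jensen's inequality, $\|A^-_0-b(X_0)\|_{[p/2]}\le\varsigma(T)$, and so $\|\bar A_T-b(X_0)\|_{[p/2]}\le2\varsigma(T)$. Since $\|\bar A_{2t}-\bar A_t\|_{[p/2]}=\varsigma(t)/2$, statement (ii) follows by telescoping.

The first part of (iii) is H\"older's inequality. For the second part, note that $\|A^-_s-A^-_{s'}\|_{[p/2]}\le2|s-s'|/T\le2^{4-\ell}$. Hence $\|b(X_s)-b(X_{s'})\|_{[p/2]}\le C\lambda^{2/\gamma'}$. The map $b\mapsto b^\gamma$ is $\gamma'$-H\"older from the positive part of the unit ball of $L_{p/2}$ to $L_{2p/(p-2)}$. Thus $\|\theta_s-\theta_{s'}\|_{[2p/(p-2)]}\le C\lambda^2$, and H\"older's inequality concludes.
\end{proof}

Let $\Av$ denote the average over $u\in[2^{-2\ell}T,2^{-\ell}T]$, with $\log u$ uniformly distributed. For these $u$, we have $[\lambda u,4u]\subset[T_0,T]$. If $|\Phi|\le B$ on $[T_0,T]$ and $\mu,\mu'\in[\lambda,4]$, then
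\begin{equation}\label{eq:shift}
|\Av\Phi(\mu u)-\Av\Phi(\mu'u)|\le CB\,|\log(\mu/\mu')|/\ell .
\end{equation}

We need to know that the chain is almost a martingale. Let
\[
d_t(x)=\E[X_t-X_0\mid X_0=x],\quad
\kappa(t)=\frac{\|\theta_0d_t(X_0)\|_{[2]}}{\sqrt t},\quad
\mathcal E(t)=\frac{\|\theta_0(X_t-X_0)\|_{[2]}^2}{t}.
\]
Given $X_0$, the variables $X_t$ and $X_{-t}$ are independent with the same law. Therefore
\[
\|\theta_0(X_t-X_{-t})\|_{[2]}^2=2t\,\mathcal E(t)-2t\,\kappa(t)^2 .
\]
For $t\in[\lambda u,u]$, Lemma~\ref{lem:scale}(iii) shows that the left side is within $C\lambda^2t$ of $2t\,\mathcal E(2t)$. So $\kappa(t)^2\le\mathcal E(t)-\mathcal E(2t)+C\lambda^2$. Since $\mathcal E\le C$, inequality \eqref{eq:shift} yields
\begin{equation}\label{eq:kappa}
\Av\kappa(\mu u)\le C\lambda,\qquad\lambda\le\mu\le1 .
\end{equation}

Next we define the width. For each power of two $s$, fix a maximal $s$-separated subset of $S$. For $t\in[T_0,T]$, let $s$ be the power of two in $[\lambda^2\sqrt t,2\lambda^2\sqrt t)$, and let $q_t(x)$ be a nearest point to $q(x)$ in the corresponding subset. Then $\|q_t(x)-x\|\le C\lambda^2\sqrt t$. Lemma~\ref{lem:ent}(i) gives $H(q_t(X_t)\mid X_0)\le Cn'$. Put
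\[
w(t)=\sup\E\langle\theta_0\,q_t(X_t),g\rangle,\qquad\omega(t)=\frac{w(t)}{\sqrt{n't}} .
\]
The supremum runs over all couplings in which $g$ is standard Gaussian in $\R^N$ and independent of $X_0$. It is attained by coupling $g$ optimally with $q_t(X_t)$, separately for each value of $X_0$. By Lemma~\ref{lem:ent}(ii), $0\le\omega\le C$.

Fix $u$, and put $a=\lambda u$ and $Z=q_u(X_{a+u})$. Given $X_a$, couple a standard Gaussian vector $G$ with $Z$ as in the definition of $w(u)$, so that
\[
\E\langle\theta_aZ,G\rangle=w(u).
\]
Take $G$ conditionally independent of the whole path given $(X_a,Z)$. Then $G$ is independent of $(X_0,X_a)$. With an independent Brownian motion $B$ in $\R^N$, define
\begin{gather*}
Y_v=v\,\theta_0Z+B_v,\qquad m_v=\E[\theta_0Z\mid X_0,G,Y_{[0,v]}],\\
I(v)=I(Z;Y_{[0,v]}\mid X_0,G).
\end{gather*}
We use two classical facts of filtering theory \citep{Du70,LS01}. First,
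\[
2I(v)=\int_0^v\|\theta_0Z-m_s\|_{[2]}^2\,ds,
\]
where the integrand is nonincreasing. Second, the innovation $W_v=Y_v-\int_0^vm_s\,ds$ is a Brownian motion independent of $(X_0,G)$. Since $W_v-B_v=\int_0^v(\theta_0Z-m_s)\,ds$, these facts give
\begin{equation}\label{eq:innov}
\E\langle\theta_0Z,W_v\rangle=2I(v),\qquad\|W_v-B_v\|_{[2]}^2\le2vI(v).
\end{equation}
The next lemma says that, once $G$ is known, little information is needed to locate $Z$.

\begin{lemma}\label{lem:key}
For $\mu\in[\lambda,1]$, there are functions $\Delta_\mu(u)\ge0$ with $\Av\Delta_\mu\le C\lambda$, and times $v_\mu=v_\mu(u)\ge0$ that are nonincreasing in $\mu$, such that
\[
\|\theta_0Z-m_{v_\mu}\|_{[2]}\le C\sqrt{\mu u},\qquad
\sqrt{I(v_\mu)}\le C\sqrt{n'}\,\frac{\Delta_\mu(u)}{\mu}.
\]
\end{lemma}

\begin{proof}
Put $c=\mu u$ and $t=a+u+c$. We run the chain for an extra time $c$, and build a competitor for $w(t)$. Let $Z'=q_t(X_t)$ and $Z''=q_c(X_t)$. Since $c\ge\lambda u$, there is a constant $C_0$ such that $\|\theta_0(Z'-Z)\|_{[2]}\le C_0\sqrt c$.

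Fix $v>0$. Given $X_{a+u}$, couple $B_v/\sqrt v$ with $Z''$ as in the definition of $w(c)$. Take it conditionally independent of the path and of $G$ given $(X_{a+u},Z'')$, and complete $B$ on $[0,v]$ by an independent bridge. By the Markov property, $B$ is still independent of $(X_0,X_a,X_{a+u},G)$. So the joint law of $(X_0,Z,G,Y)$ is unchanged, and \eqref{eq:innov} still holds. The vector
\[
\frac{\sqrt u\,G+\sqrt c\,W_v/\sqrt v}{\sqrt{u+c}}
\]
is standard Gaussian and independent of $X_0$. Therefore
\begin{equation}\label{eq:comp}
\sqrt{u+c}\,w(t)\ge\sqrt u\,\E\langle\theta_0Z',G\rangle+\sqrt{c/v}\;\E\langle\theta_0Z',W_v\rangle .
\end{equation}

For the first term on the right, write
\[
\E\langle\theta_0Z',G\rangle=w(u)+\E\langle(\theta_0-\theta_a)(Z-X_a)+U,\,G\rangle,
\]
where $U=\E[\theta_0(Z'-Z)\mid X_0,X_a,Z]$. The vector $Z'-Z$ is within $C\lambda^2\sqrt u$ of $X_t-X_{a+u}$. The conditional mean of the latter, given the path up to time $a+u$, is $d_c(X_{a+u})$. By Jensen's inequality and Lemma~\ref{lem:scale}(iii), $\|U\|_{[2]}\le\sqrt c\,\kappa(c)+C\lambda^2\sqrt u$. Lemma~\ref{lem:ent}(ii), with $\cG=\sigma(X_0,X_a)$ and $\xi=Z$, now gives
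\begin{equation}\label{eq:first}
\E\langle\theta_0Z',G\rangle\ge w(u)-C\sqrt{n'u}\,(\kappa(c)+\lambda^2).
\end{equation}

For the second term, \eqref{eq:innov} and the Cauchy--Schwarz inequality give
\[
\E\langle\theta_0Z',W_v\rangle\ge2I(v)-C_0\sqrt{2cvI(v)}+\E\langle\theta_0(Z'-Z),B_v\rangle .
\]
As $B_v$ is independent of $(X_0,X_{a+u})$, and $Z$ is a function of $X_{a+u}$, the last expectation equals
\[
\sqrt v\,w(c)+\E\langle(\theta_0-\theta_{a+u})(Z''-X_{a+u})+\theta_0(Z'-Z''),\,B_v\rangle .
\]
The vector paired with $B_v$ has $[2]$-norm at most $C\lambda^2\sqrt u$. Also, $H(Z',Z''\mid X_{a+u})\le Cn'$ by Lemma~\ref{lem:ent}(i). Applying Lemma~\ref{lem:ent}(ii) again, we obtain
\begin{equation}\label{eq:second}
\frac{\E\langle\theta_0Z',W_v\rangle}{\sqrt v}\ge\frac{2I(v)}{\sqrt v}-C_0\sqrt{2cI(v)}+w(c)-C\lambda^2\sqrt{n'u}.
\end{equation}

Combining \eqref{eq:comp}, \eqref{eq:first} and \eqref{eq:second}, we find that for every $v>0$,
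\begin{equation}\label{eq:main}
\sqrt{2cI(v)}\,\Big(\sqrt{2I(v)/v}-C_0\sqrt c\Big)\le u\sqrt{n'}\,\Delta_\mu(u),
\end{equation}
where, for a suitable constant $C_1$,
\begin{align*}
\Delta_\mu(u)={}&\sqrt{(1+\mu)(1+\mu+\lambda)}\;\omega\big((1+\mu+\lambda)u\big)-\omega(u)-\mu\,\omega(\mu u)\\
&+C_1\big(\kappa(\mu u)+\lambda^2\big).
\end{align*}
Letting $v\to0$ in \eqref{eq:main} shows that $\Delta_\mu\ge0$. The square root in $\Delta_\mu$ is at most $1+\mu+\lambda/2$. So \eqref{eq:shift} and \eqref{eq:kappa} give
\[
\Av\Delta_\mu\le C\lambda+C\,\frac{1+\mu\log(1/\mu)}{\ell}\le C\lambda .
\]

Finally, put $v_\mu=\inf\{v>0:2I(v)\le4C_0^2cv\}$. This is finite because $I(v)$ is bounded, and it is nonincreasing in $\mu$. The estimation error is continuous and nonincreasing in $v$, so $\|\theta_0Z-m_{v_\mu}\|_{[2]}^2\le4C_0^2c$. If $v_\mu=0$, then $I(v_\mu)=0$. Otherwise $2I(v_\mu)=4C_0^2cv_\mu$, and \eqref{eq:main} reads $C_0c\sqrt{2I(v_\mu)}\le u\sqrt{n'}\Delta_\mu(u)$.
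\end{proof}

The last lemma converts information into a gradient bound. We state it in units where $u=1$, so that $a=\lambda$. An \emph{observation} is a random variable $O$ whose conditional law, given the path up to time $\lambda$, depends only on $(X_0,X_\lambda)$. Fix a value $z$ of $X_0$ and a time $\tau\in(0,\lambda)$. For $x$ in the communicating class of $z$, let $\nu_x$ be the law of $O$ given $X_0=z$ and $X_\tau=x$. These laws are mutually absolutely continuous. For a quantity $\Xi$ depending on $(\tau,z,x,y)$, put
\[
\cA[\Xi]=\frac1\lambda\int_0^\lambda\sum_{z,x,y}\pi(z)P_\tau(z,x)\,r(x,y)\|x-y\|\;\Xi\;d\tau .
\]

\begin{lemma}\label{lem:grad}
Let $O$ be an observation with $I(X_\lambda;O\mid X_0)\le I_*$.
\begin{itemize}
\item[(i)] Let $U(\tau,z,x,o)$ take values in $[0,U_*]$, with $\E\,U(\tau,X_0,X_\tau,O)^2\le\upsilon^2$ for all $\tau$. Then
\[
\cA\Big[\int U\,d|\nu_y-\nu_x|\Big]\le2\upsilon\sqrt{I_*/\lambda}+\varepsilon U_*I_*/\lambda .
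\]
\item[(ii)] Let $R$ be a bounded random vector such that $(O,R)$ is an observation. Let $R_x(o)=\E[R\mid X_0=z,X_\tau=x,O=o]$. Then
\[
\cA\Big[\int|R_y-R_x|_2\,d\nu_y\Big]\le\|R\|_{[2]}/\sqrt\lambda .
\]
\end{itemize}
\end{lemma}

\begin{proof}
Fix $z$. Let $f_\tau(x,o)$ be the density of $\nu_x$ with respect to a fixed dominating measure. For each $o$, we have $f_\tau=P_{\lambda-\tau}f_\lambda$. Let $\Phi$ be convex and smooth, with Bregman divergence $D_\Phi(f',f)=\Phi(f')-\Phi(f)-\nabla\Phi(f)\cdot(f'-f)$. Kolmogorov's equation gives, conditionally on $X_0=z$,
\begin{equation}\label{eq:dynkin}
\frac d{d\tau}\,\E\,\Phi(f_\tau(X_\tau))=\E\sum_yr(X_\tau,y)\,D_\Phi\big(f_\tau(y),f_\tau(X_\tau)\big).
\end{equation}
Take $\Phi(f)=f\log f$, for which $D_\Phi(f',f)\ge(\sqrt{f'}-\sqrt f)^2$. Integrate \eqref{eq:dynkin} over $o$, $\tau$ and $z$. The left side becomes $I(X_\lambda;O\mid X_0)$, so
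\[
\int_0^\lambda\sum_{z,x,y}\pi(z)P_\tau(z,x)r(x,y)\int\big(\sqrt{d\nu_y}-\sqrt{d\nu_x}\big)^2\,d\tau\le I_* .
\]
Now use $|f'-f|\le2\sqrt f\,|\sqrt{f'}-\sqrt f|+(\sqrt{f'}-\sqrt f)^2$. The first part is handled by the Cauchy--Schwarz inequality and $\sum_yr(x,y)\|x-y\|^2\le1$. The second is handled by $\|x-y\|\le\varepsilon$. This proves (i).

The pair $(f_\tau(x,o),f_\tau(x,o)R_x(o))$ evolves under the same semigroup. Apply \eqref{eq:dynkin} to it with $\Phi(f,\zeta)=|\zeta|_2^2/f$. The divergence is $f_\tau(y,o)|R_y(o)-R_x(o)|_2^2$, and the integral of the left side is at most $\|R\|_{[2]}^2$. The Cauchy--Schwarz inequality gives (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:chain}]
\emph{Step 1: choice of the scale.} Let $\eta_k=2^{-k}$ for $0\le k\le J$, where $J$ is the first index with $\eta_J\le\lambda^{7/16}$. Then $\eta_k^2\in[\lambda,1]$. Lemma~\ref{lem:key} gives
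\[
\Av\sum_{k=0}^J\frac{\Delta_{\eta_k^2}(u)}{\eta_k}\le\frac{C\lambda}{\eta_J}.
\]
By \eqref{eq:shift} and Lemma~\ref{lem:scale}(i), we also have $\Av[\cH((1+\lambda)u)-\cH(u)]\le C\lambda n$. Both averaged quantities are nonnegative. Fix $u$ at which each is at most three times its bound.

Put $Q=q(X_{a+u})$ and $v_k=v_{\eta_k^2}$, and define
\[
O_k=(G,Y_{[0,v_k]}),\qquad \hat m_k=m_{v_k},\qquad I_k=I(v_k).
\]
The observations $O_k$ are nested. Since $G$ is independent of $(X_0,X_a)$, data processing gives $I(X_a;O_k\mid X_0)\le I_k$. Also $I(X_a;Q\mid X_0)=\cH(a+u)-\cH(u)$.

Divide times by $u$ and lengths by $\sqrt u$. This changes neither $b$ nor the first expression in \eqref{eq:goal}. In the new units,
\begin{equation}\label{eq:summary}
\begin{gathered}
\|\theta_0Z-\hat m_k\|_{[2]}\le C\eta_k,\qquad
\sum_{k=0}^J\eta_k\sqrt{I_k/\lambda}\le C\lambda^{1/16}\sqrt{n'},\\
I(X_\lambda;Q\mid X_0)\le C\lambda n .
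\end{gathered}
\end{equation}
Moreover $Z$ is a function of $Q$, and both are within $C\lambda^2$ of $X_{1+\lambda}$. We shall prove that
\begin{equation}\label{eq:target}
\cA\big[\W(K_x^{1+\lambda-\tau},K_y^{1+\lambda-\tau})\big]\le C\delta\sqrt n,
\qquad\text{where }\delta=\lambda^{1/(32p^2)}.
\end{equation}

\emph{Step 2: smoothing the test function.} Fix $(\tau,z,x,y)$, and write $\E_x$ for expectation given $X_0=z$ and $X_\tau=x$. By Kantorovich duality, the distance in \eqref{eq:target} equals $\E_y\phi(Q)-\E_x\phi(Q)$ for some $1$-Lipschitz function $\phi$ on $\ell_p^N$.

Put $D=\delta^{-p/2}$ and $\theta=b(z)^\gamma$. Let $\Pi$ be the coordinatewise projection onto the box $[-D\sqrt{b(z)},D\sqrt{b(z)}]$. For all vectors $\xi,\xi'$,
\[
\|\Pi\xi-\Pi\xi'\|^p\le\sum_i\big(2D\sqrt{b_i(z)}\big)^{p-2}(\xi_i-\xi_i')^2=(2D)^{p-2}\,|\theta(\xi-\xi')|_2^2 .
\]
Hence there is a function $\psi$ on $\R^N$ with $\psi(\theta\xi)=\phi(z+\Pi(\xi-z))$, which ignores the coordinates where $\theta$ vanishes. It is $2/p$-H\"older for $|\cdot|_2$ with constant $2D$, and its oscillation is at most $2D$.

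We use the regularization of \citet{LL86}: for bounded uniformly continuous $\psi$, the function
\[
h(\zeta)=\sup_{\zeta'}\Big(\psi_s(\zeta')-\frac{|\zeta-\zeta'|_2^2}{s}\Big),\qquad
\psi_s(\zeta')=\inf_{\zeta''}\Big(\psi(\zeta'')+\frac{|\zeta'-\zeta''|_2^2}{2s}\Big),
\]
satisfies $\psi_s\le h\le\psi$ and has a $(2/s)$-Lipschitz gradient. Take $1/(2s)=(2D/\delta)^p$. The H\"older bound then gives $|h-\psi|\le\delta$. Since $h$ has oscillation at most $CD$, both $|\nabla h|_2$ and the Lipschitz constant of $\nabla h$ are at most
\[
\beta:=C(D/\delta)^p\le C\delta^{-p^2}=C\lambda^{-1/32}.
\]

\emph{Step 3: decomposition.} Put $\hat m_{-1}=\theta z$, $R=\theta Z-\hat m_J$ and $\rho=\lambda^{5/16}$. The Taylor remainder $\Gamma=h(\theta Z)-h(\hat m_J)-\langle\nabla h(\hat m_J),R\rangle$ satisfies $|\Gamma|\le\beta\min(2|R|_2,|R|_2^2)$. We have
\begin{align*}
\phi(Q)=h(\hat m_{-1})&+\big[\phi(Q)-h(\theta Z)\big]+\sum_{k=0}^J\big[h(\hat m_k)-h(\hat m_{k-1})\big]\\
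&+\langle\nabla h(\hat m_J),R\rangle+\Gamma\one_{|R|_2>\rho}+\Gamma\one_{|R|_2\le\rho}.
\end{align*}
The first term is constant and cancels in $\E_y-\E_x$. We bound each other term by Lemma~\ref{lem:grad}, using an envelope $U$ that does not depend on $\phi$. All envelopes and all informations are bounded in terms of $p$, $n$ and the diameter of $V\cup S$. As $\varepsilon$ is small, the terms $\varepsilon U_*I_*/\lambda$ add up to at most $1$, and we omit them.

\emph{The approximation error.} The term $\phi(Q)-h(\theta Z)$ is a function of the observation $Q$. It is bounded by
\[
U=\big\|\big(|Q-z|-D\sqrt{b(z)}\big)_+\big\|+C\lambda^2+\delta .
\]
Choose $t'\in[1+\lambda,4]$ that is a power of two in the original units. Then $A[0,1+\lambda]\le4\bar A_{t'}$, where $\bar A_{t'}=A[0,t']/t'$. Writing $X=X_{1+\lambda}-X_0$, we get
\[
\big(|X|-D\sqrt{b(X_0)}\big)_+\le\Big(|X|-\frac D2\sqrt{A[0,1+\lambda]}\Big)_++D\,|\bar A_{t'}-b(X_0)|^{1/2}.
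\]
Lemmas~\ref{lem:mom} and~\ref{lem:scale}(ii) give $(\E U^2)^{1/2}\le C(D^{-2/p}+D\lambda+\delta)\le C\delta$. By \eqref{eq:summary}, this term contributes at most $C\delta\sqrt n$.

\emph{The telescoping sum.} Its $k$-th term is a function of $O_k$. It has envelope $\beta|\hat m_k-\hat m_{k-1}|_2$, whose $L^2$ norm is at most $C\beta\eta_k$. By \eqref{eq:summary}, the sum contributes at most $C\beta\lambda^{1/16}\sqrt{n'}$.

\emph{The linear term.} With the notation of Lemma~\ref{lem:grad} for $O=O_J$, the difference of its expectations under $\E_y$ and $\E_x$ is at most
\[
\beta\int|R_y-R_x|_2\,d\nu_y+\beta\int|R_x|_2\,d|\nu_y-\nu_x| .
\]
The two parts of that lemma bound its contribution by
\[
C\beta\eta_J\big(1/\sqrt\lambda+\sqrt{I_J/\lambda}\big)\le C\beta\lambda^{1/16}\sqrt{n'} .
\]

\emph{The large remainder.} The event $F=\{|R|_2>\rho\}$ has probability at most $C\eta_J^2/\rho^2\le C\lambda^{1/4}$. The term $\Gamma\one_F$ is a function of the observation $(O_J,Z^F)$. By Lemma~\ref{lem:ent}(i), the information in this observation is at most $I_J+C\lambda^{1/4}n'$. The envelope $2\beta|R|_2\one_F$ has $L^2$ norm at most $C\beta\eta_J$. The contribution is at most
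\[
C\beta\eta_J\big(\sqrt{I_J/\lambda}+\lambda^{-3/8}\sqrt{n'}\big)\le C\beta\lambda^{1/16}\sqrt{n'} .
\]

\emph{The small remainder.} The last term is bounded by $\beta\rho^2$. It is a function of $(O_J,Z)$, whose information is at most $I_J+Cn'$. Since $\rho^2=\lambda^{5/8}\le\eta_J$, it contributes at most
\[
C\beta\rho^2\big(\sqrt{I_J/\lambda}+\sqrt{n'/\lambda}\big)\le C\beta\lambda^{1/16}\sqrt{n'} .
\]

\emph{Step 4: conclusion.} We have $\beta\lambda^{1/16}\sqrt{n'}\le C\lambda^{1/32}\sqrt{n\log(1/\lambda)}\le C\delta\sqrt n$. This proves \eqref{eq:target}. Since $\sum_z\pi(z)P_\tau(z,x)=\pi(x)$, the left side of \eqref{eq:target} is an average over $t$ of the first expression in \eqref{eq:goal}. So that expression is at most $C\delta\sqrt n$ for some $t$, which lies in $[u,2u]$ in the original units. For this $t$, Lemma~\ref{lem:mom} gives $\E\|q(X_t)-X_0\|\le C\sqrt u\le Cn^{1/4}$. Finally, $\delta=(\log n)^{-\gamma'/(128p^3)}$.
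\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
For $p>2$ and $n\ge n_0$, combine Theorem~\ref{th:chain} with Propositions~\ref{prop:dual} and~\ref{prop:glue}. For $n<n_0$, condition \textbf{(H1)} also holds with $n_0$, and we enlarge $C$. The case $p=2$ follows because $L_2$ embeds isometrically in $L_4$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Every subset of $E$ satisfies \textbf{(H1)}, so the first claim follows from Theorem~\ref{th:main}. For $p<2$, comparing norms gives $\e(\ell_p^n)\le n^{1/p-1/2}\e(\ell_2^n)=o(n^{1/p})$. Since $\SEP(\ell_p^n)\asymp n^{\max(1/2,1/p)}$, the ratio tends to zero for every finite $p$. For $p=\infty$, both moduli have order $\sqrt n$ by \citet{Na24}.
\end{proof}

\end{document}
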